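\documentclass[twoside]{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{proc}{Procedure}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\begin{document}
\title{The perimeter generating function for drained polyominoes, \\ a solvable superset of self-avoiding polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solvable models of lattice polygons are usually obtained from self-avoiding polygons by imposing convexity or directedness. We enlarge the set of self-avoiding polygons instead. A \textit{drained polyomino} is a polyomino with slits, in which water running east or north along the slits can escape from every slit and every hole. Its boundary is a single closed walk that may touch itself but never crosses itself. Every self-avoiding polygon is a drained polyomino.

We prove that the number of drained polyominoes with horizontal perimeter $2m$ and vertical perimeter $2n$ is
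\[
\frac{1}{2mn}\binom{m+n-2}{m-1}\binom{2m+2n-2}{2m-1}.
\]
The perimeter generating function is algebraic. The number of drained polyominoes with perimeter $2N$ is asymptotic to $8^{N-1}N^{-5/2}/\sqrt{3\pi}$, and their typical diameter is $N^{3/4+o(1)}$. Thus the model has both of the critical exponents that Nienhuis predicted for self-avoiding polygons.
\end{abstract}

\section{Introduction}

Counting the self-avoiding polygons of the square lattice by perimeter is an old open problem \cite{book}. The usual response is to impose a restriction under which a polyomino can be built layer by layer. Column-convex polyominoes have an algebraic perimeter generating function \cite{Delest}, and Fereti\'{c} \cite{Feretic} proved the same for nondirected diagonally convex polyominoes. He closed his paper by considering how well such models approximate self-avoiding polygons.

Critical exponents are the most demanding test of such an approximation. According to Nienhuis \cite{Nienhuis}, the number of self-avoiding polygons with perimeter $2N$ should behave like $C\kappa^N N^{-5/2}$, and their typical diameter should be about $N^{3/4}$. Column-convex polyominoes have $N^{-3/2}$ and $N$ instead. On the square lattice, both predictions are open. On the honeycomb lattice, the growth constant is known \cite{DCS}, and recent preprints obtain the exponent $3/4$ for walks \cite{OpenAIwalks} and for critically weighted polygons conditioned to be long \cite{OpenAIpolygons}. Those results are asymptotic and do not give the numbers of polygons.

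Here we solve a model in which the shape is not restricted at all. We let the boundary touch itself, subject to a one-way rule at the places of touch, and we call the resulting objects drained polyominoes. They are counted by a product formula (Theorem 1), and they have both of the exponents $5/2$ and $3/4$ (Theorems 1 and 2). To our knowledge, this is the first exactly solved model of non-crossing lattice polygons with these two exponents. We do not solve self-avoiding polygons themselves.

The main step is to show that a certain weighted count does not change when one row is made taller. A very tall row separates the polyomino into two parts that no longer interact. The idea of changing the size of one piece is due to Kenyon and Winkler \cite{KW}, who used it to reprove the formula of Brydges and Imbrie \cite{BI} for continuum branched polymers. The cancellation that makes it work for lattice polygons is a different one. We solve the resulting equations by Tutte's method of invariants, in the spirit of \cite{BBMR}. The same equations describe branching surfaces that are free to overlap themselves, akin to the fighting fish of \cite{fish}, and this leads to the exponent $3/4$.

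Section 2 contains the definitions, and Section 3 introduces three ways of deforming a polyomino. The functional equations are derived in Section 4 and solved in Section 5. Section 6 gives the enumeration, and Section 7 gives the size exponent. Section 8 compares the model with self-avoiding polygons.

\section{Definitions}

\subsection{Drained polyominoes}

Polyominoes are counted up to translation, and the cells outside a polyomino are called \textit{empty}. A \textit{slit polyomino} is a polyomino in which some of the edges shared by two of its cells are declared to be \textit{slits}. We require that the cells remain connected through the shared edges that are not slits. Each slit contributes two edges to the perimeter.

Water is allowed to make three kinds of moves:
\begin{itemize}
\item along a slit, eastwards or northwards;
\item from an empty cell to any of its corners;
\item from a lattice point into an incident empty cell, unless that cell lies southwest of the point.
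\end{itemize}
In particular, water passes freely between empty cells that share an edge. A slit polyomino is \textit{drained} if water can run arbitrarily far from every slit and from every empty cell.

A self-avoiding polygon, with no slits, is drained. The $2\times2$ square with one slit is drained if the slit goes east or north from the centre. The $3\times3$ square without its central cell and one corner cell is drained unless the missing corner is the southwestern one.

Let $p_{m,n}$ be the number of drained polyominoes with horizontal perimeter $2m$ and vertical perimeter $2n$, and let
\[
P(x,y)=\sum_{m,n\ge1}p_{m,n}x^my^n .
\]
Reflection in the main diagonal preserves the rules, so $p_{m,n}=p_{n,m}$.

\subsection{Rows and legal trees}

Consider finitely many axis-parallel rectangles with disjoint interiors. A \textit{contact} is a horizontal segment of positive length along which two of them meet. The rectangles and the contacts are the vertices and edges of a plane graph, the \textit{contact graph}.

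Let $T$ be a spanning tree of this graph. Suppose that two rectangles not adjacent in $T$ touch at a point. Draw a simple closed curve that goes from one to the other through this point and returns along $T$. The inside of the curve is the \textit{pocket} of the touch. A contact outside $T$ is \textit{legal} if its pocket lies on the west of the place where the curve crosses it. The tree $T$ is \textit{legal} if all contacts outside $T$ are legal.

A \textit{row} is a rectangle of height one.

\begin{lem}
Drained polyominoes are in bijection with the following data: a set of rows with lattice corners and disjoint interiors, a spanning tree $T$ of their contact graph, and, for each $e\in T$, an integer \emph{glued length} between $1$ and the length of $e$. The data are subject to two conditions.
\begin{itemize}
\item[(D1)] The tree $T$ is legal.
\item[(D2)] If the right side of a row touches the left side of a row on the same level or one level lower, then the pocket lies below the touch.
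\end{itemize}
Here $n$ is the number of rows, and $m$ is the sum of their widths minus the sum of the glued lengths.
\end{lem}

\begin{proof}
Divide a drained polyomino into maximal horizontal runs of cells not separated by slits. Within a contact, the edges that are not slits form an initial segment from the west, since otherwise some slit would have no outlet. Let $T$ consist of the contacts where this segment is nonempty, and let the glued length be its length. The graph $T$ is connected. It has no cycle, because a cycle would enclose water. If (D1) or (D2) failed, then water on the pocket side of the touch could not pass through the touch, which is its only exit.

Conversely, given the data, glue the prescribed initial segments and make all other edges shared by two rows into slits. The glued rows form a disc, so the union of the slits and the closed empty cells is connected. Define a \textit{gate} to be a slit, or a lattice point at which exactly the southwestern and northeastern cells are empty. Each gate is crossed by a closed curve that otherwise stays in the disc. The inside of that curve lies west, south or southwest of the gate. This is clear for a slit in a contact of $T$, and follows from (D1) and (D2) for the other gates. A simple path to infinity through slits and empty cells can cross a gate only outwards, since it could not cross it again. Hence water can follow this path.
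\end{proof}

\subsection{Layouts}

We shall count drained polyominoes through an auxiliary model. A \textit{block} of \textit{size} $b-a$ is a rectangle $[a,b+\frac12]\times I$, where $a\le b$ are integers and $I$ is an interval. The vertical line with abscissa $0$ is called the \textit{axis}. A \textit{floor} is a block with $a=0$ that is infinite downwards, and a \textit{ceiling} is a block with $a=0$ that is infinite upwards.

A \textit{layout} is a finite set of blocks with disjoint interiors and a connected contact graph, taken up to vertical translation. It has \textit{bound} $R$ if all its abscissae lie in $[0,R+\frac12]$. Every contact $e$ has length $\lambda_e+\frac12$ for some integer $\lambda_e\ge0$.

In a layout, a left side never touches a right side. Hence the union of the blocks is a thickening of the contact graph. The components of its complement are the \textit{faces} of that graph, and every vertical side borders exactly one face.

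Put
\[
\beta_+(\lambda)=\sum_{g=0}^{\lambda}x^{-g},\qquad \beta_-(\lambda)=\sum_{g=1}^{\lambda}x^{-g}.
\]
Given a layout, a spanning tree $T$ and a root block, we define the \textit{weight} as a product. A finite block of size $w$ contributes $yx^w$. A contact $e\in T$ contributes $\beta_+(\lambda_e)$ if one crosses it upwards when going away from the root, and $\beta_-(\lambda_e)$ otherwise. With a fixed bound, each coefficient of $y$ in the sums below is a finite sum.

\section{Three deformation procedures}

\subsection{Twisting}

Take the data of Lemma 1. Let the root be the lowest of the leftmost rows, and place its left side on the axis. A row is \textit{rising} if it is the root or lies above its parent in $T$. Otherwise it is \textit{falling}.

Glue the rows along the whole of each contact in $T$, and shrink the resulting disc slightly, so that its boundary is a simple curve. Walk round this curve counterclockwise from the lower left corner of the root, initially facing south. The \textit{index} of a vertical side is the total signed angle turned on reaching it, divided by $\pi$. Left sides have even indices and right sides have odd indices. The left side of the root comes last and has index $2$.

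These definitions also apply to rows with real abscissae and to any root on the axis, provided that nothing lies left of the axis. They have the following consequences.
\begin{itemize}
\item[(I1)] If a left side touches a right side, then the index of the left side minus that of the right side is $1$ when the pocket is below, and $-1$ when it is above.
\item[(I2)] For the two sides of a row, this difference is $1$ if the row is rising and $-1$ if it is falling. The same holds for the sides at the two ends of the contact between the row and its parent. (If one end is the starting point of the walk, use the side of the lower row.)
\item[(I3)] A side on the axis has index $0$ if it is lower than the root, and index $2$ otherwise. A side with maximal abscissa has index $1$.
\end{itemize}
Each statement follows because a simple closed curve turns by $\pm2\pi$. For (I1), close the boundary arc lying in the pocket at the point of touch; this gives a clockwise curve. For (I2), cut the disc along a horizontal chord and take the piece that does not contain the starting point. For (I3), take the arc from the starting point to the side and close it outside the bounding box.

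\begin{proc}[twisting]
Let $\delta$ grow from $0$ to $\frac12$, and displace each vertical side of index $k$ by $\delta(k-2)$ to the right. Keep the tree $T$, and keep the length of the unglued part of each contact in $T$.
\end{proc}

Let $P^R$ be the part of $P$ coming from polyominoes whose bounding box has width at most $R+1$.

\begin{lem}
The series $P^R/x$ is the total weight of layouts of rows with bound $R$, with a legal tree, and with any row touching the axis as the root.
\end{lem}

\begin{proof}
For $0<\delta\le\frac12$, a \textit{$\delta$-state} consists of rows with disjoint interiors, a legal tree, a root touching the axis, and glued lengths, such that:
\begin{itemize}
\item nothing lies left of the axis;
\item each side of index $k$ has its abscissa in $\mathbb Z+\delta(k-2)$;
\item each unglued part has a nonnegative integer length, and the glued length between a row and its parent is at least $1-\delta$ for a rising row and at least $1+\delta$ for a falling row.
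\end{itemize}

We claim that varying $\delta$ in either direction within $(0,\frac12]$ turns states into states. By (I2), widths and glued lengths change at rate $-1$ for rising rows and $+1$ for falling rows, so they remain at least $\frac12$. By (I1), a first touch between a left side and a right side would involve abscissae that differ by an integer $\pm\,\delta$, which is impossible. Thus no overlap arises, and no contact appears or disappears. By (I3), a side on the axis either does not move or has index $0$. The latter requires $\delta=\frac12$, and then the side moves to the right as $\delta$ decreases. This proves the claim.

Now let $\delta$ tend to $0$. A state becomes a set of lattice rows with a tree and positive integer glued lengths. We determine which such data give states for small $\delta$. The existing contacts must satisfy (D1). By (I1), a left side and a right side that touch move apart if the pocket is below. If the pocket is above, they move past each other, and there are three cases. If the two rows are on the same level, they overlap. If the right-hand row is lower, an illegal contact appears. If it is higher, a legal contact appears. So the remaining condition on touches is exactly (D2). Finally, by (I3), nothing crosses the axis precisely when the root is the lowest row on it.

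Twisting is therefore a bijection from drained polyominoes to $\frac12$-states. These are the layouts in the statement, with glued lengths $g+\frac12$, where $0\le g\le\lambda_e$ for a rising row and $1\le g\le\lambda_e$ for a falling row. By (I2), the sum of the sizes minus the sum of the numbers $g$ is $m-1$. Summing over $g$ gives the factors $\beta_\pm$. By (I3), twisting lowers the maximal abscissa by $\frac12$.
\end{proof}

\subsection{Sliding}

Let $C$ be an oriented cycle in the contact graph of a layout, or a path from a floor to a ceiling. In either case $C$ divides the faces into those on its left and those on its right. For $e\in C$, put $\sigma_e=+1$ if $C$ crosses $e$ upwards, and $\sigma_e=-1$ otherwise.

\begin{proc}[sliding]
Choose $d\in\{1,-1\}$ such that $\lambda_e+d\sigma_e\ge0$ for all $e\in C$. Add $d$ to the abscissa of every vertical side that borders a face on the right of $C$. If $C$ is a cycle, translate the result so that the sides bordering unbounded faces return to their places.
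\end{proc}

\begin{lem}
Sliding gives a layout with the same plane contact graph. It adds $d\sigma_e$ to $\lambda_e$ for $e\in C$ and does not change the other contact lengths.

For a cycle, the total size of the finite blocks grows by $d\sum\sigma_e$. The bound, the sizes of the infinite blocks and the set of blocks touching the axis are preserved.

For a path, the total size of the finite blocks grows by $d(\sum\sigma_e-1)$. The sizes of the floor and the ceiling, and the bound, grow by $d$.
\end{lem}

\begin{proof}
Perform the motion continuously. The pattern of contacts and faces can change only when a contact, or a horizontal chord of a face, shrinks to a point. (A block cannot shrink to a segment without losing its contacts.) The two ends of a chord of a face move together. Each end of a contact moves with the adjacent face. So a contact outside $C$ keeps its length, and a contact in $C$ changes its length linearly by $d\sigma_e$, staying at least $\frac12$. Hence the pattern does not change.

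A block between consecutive edges $e,e'$ of $C$ grows by $d(\sigma_e+\sigma_{e'})/2$, and a block outside $C$ keeps its size. On a path, the first and last signs are $+1$. This gives the total sizes. The remaining claims hold because the sides of infinite blocks, and at every moment the sides with extreme abscissae, border unbounded faces.
\end{proof}

Sliding will be combined with
\begin{equation}\label{shift}
\beta_-(0)=0,\qquad \beta_{-\sigma}(\lambda+\sigma)=x^{-\sigma}\beta_\sigma(\lambda)\quad(\sigma=\pm1,\ \ \lambda\ge0,\ \ \lambda+\sigma\ge0).
\end{equation}
We also need two telescoping sums. Since $\beta_\sigma-\beta_{-\sigma}=\sigma$, we have
\begin{equation}\label{tel1}
\prod_i\beta_{\sigma_i}(\lambda_i)-\prod_i\beta_{-\sigma_i}(\lambda_i)
=\sum_c\sigma_c\prod_{i<c}\beta_{\sigma_i}(\lambda_i)\prod_{i>c}\beta_{-\sigma_i}(\lambda_i).
\end{equation}
For any finite, possibly empty, sequence of signs $\varepsilon_i$, we have
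\begin{equation}\label{tel2}
[\text{all }\varepsilon_i=1]-[\text{all }\varepsilon_i=-1]
=\sum_c\varepsilon_c\,[\varepsilon_i=-1\text{ for }i<c]\,[\varepsilon_i=1\text{ for }i>c],
\end{equation}
where the brackets denote indicators.

\subsection{Stretching}

Consider layouts with bound $R$ in which one special block $M$ touches the axis and has height $H$, while all other finite blocks are rows. We work in any one of three settings.
\begin{itemize}
\item[(a)] There is no infinite block, and $M$ is the root.
\item[(b)] The only infinite block is a floor of given size, which is the root, and $M$ is the highest block touching the axis.
\item[(c)] The only infinite block is a ceiling of given size, which is the root, and $M$ is the lowest block touching the axis.
\end{itemize}
Let $Z(H)$ be the total weight of these layouts with legal trees.

\begin{proc}[stretching]
Raise or lower the top of $M$, together with all blocks that the tree joins to $M$ through its top.
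\end{proc}

\begin{lem}
$Z(H)$ is the same for all integers $H\ge1$.
\end{lem}

\begin{proof}
Take a layout with integer $H$ and any spanning tree $T$. The contacts outside $T$ form a spanning tree $T^*$ of the dual graph. Direct each of them from the face at its western end to the face at its eastern end. A contact is legal exactly when it points towards the outer face in $T^*$.

The face on the left of $M$ is the outer face. Let $f$ be the face on its right. Call a contact \textit{critical} if stretching moves exactly one of the two horizontal sides that meet in it. This happens when its cycle with $T$ passes through $M$ from bottom to top, that is, when the cycle encloses $f$. So the critical contacts form the path of $T^*$ from $f$ to the outer face.

Orient such a cycle upwards through $M$. It is then clockwise, and it crosses its critical contact from the moving part to the fixed part. The contact is legal if and only if this crossing is downwards. Thus raising the top of $M$ opens the legal critical contacts and turns the illegal ones into overlaps. Lowering does the opposite.

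At integer heights, all vertical gaps and overlaps have integer sizes. It follows that $Z(H+\frac12)=Z(H)$. It also follows, for $H\ge2$, that $Z(H-\frac12)$ is the total weight at height $H$ of the trees whose critical contacts are all illegal and whose other non-tree contacts are legal. Stretching preserves the order of the blocks along the axis, and hence the setting.

It remains to prove that $Z(H)=Z(H-\frac12)$. Apply \eqref{tel2} to the critical contacts, listed from $f$ outwards, with $\varepsilon=1$ meaning legal. The difference $Z(H)-Z(H-\frac12)$ becomes a signed sum over layouts, trees $T$ and critical contacts $c$. In each term, the critical contacts before $c$ are illegal, and all remaining contacts outside $T+c$ are legal.

Put $U=T+c$, and orient the unique cycle $C$ of $U$ counterclockwise. The sign of the term is $\sigma_c$. The dual forest $T^*-c$ has one tree inside $C$ and one outside. The conditions on the term say precisely that $C$ encloses $f$, that the inner tree is directed towards $f$, and that the outer tree is directed towards the outer face. \textit{These conditions depend on $U$ but not on the choice of $c\in C$.} Therefore
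\[
Z(H)-Z(H-\tfrac12)=\sum_{\text{layout},\,U}\ \sum_{c\in C}\sigma_c\cdot\text{weight}(U-c).
\]

List the edges of $C$ starting from the block of $C$ nearest to the root in $U$. Going away from the root in $U-c$, one crosses the edges before $c$ forwards and the edges after $c$ backwards. By \eqref{tel1}, the inner sum is $F^+-F^-$, where
\[
F^\pm=Q\prod_{e\in C}\beta_{\pm\sigma_e}(\lambda_e)
\]
and $Q$ is the contribution of the blocks and of the edges of $U$ outside $C$.

Since $\beta_-(0)=0$, we can slide along $C$ with $d=1$ whenever $F^+\ne0$, and with $d=-1$ whenever $F^-\neq0$. By Lemma 3, sliding preserves the setting and the conditions on $U$. With $d=1$, it multiplies $Q$ by $x^{\sum\sigma_e}$. So \eqref{shift} shows that the new $F^-$ equals the old $F^+$. All terms cancel.
\end{proof}

\section{The functional equations}

We define four total weights of layouts with bound $R$ and legal trees, in which all finite blocks are rows.
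\begin{itemize}
\item $A^R_\ell$ counts layouts with a floor of size $\ell$ and no ceiling, rooted at the floor.
\item $B^R_\ell$ counts layouts with a ceiling of size $\ell$ and no floor, rooted at the ceiling.
\item $V^R_{\ell,w}$ and $\overline V^R_{\ell,w}$ count layouts with a floor of size $\ell$ and a ceiling of size $w$, rooted at the floor and at the ceiling respectively.
\end{itemize}
Here $0\le\ell,w\le R$. We also put $A^R_{-1}=B^R_{-1}=1$. The part of $A^R_\ell$ in which no row touches the axis is then $A^{R-1}_{\ell-1}$, and likewise for $B$.

Fix the number of rows, and take $H$ larger than this number in Lemma 4. The blocks joined to the top of $M$ can no longer meet those joined to its bottom. For the former $M$ acts as a floor, and for the latter it acts as a ceiling. In setting (b), the original floor is joined to the bottom of $M$, since otherwise it would overlap $M$. Setting (c) is similar. Comparing with $H=1$, and using Lemma 2 in setting (a), we obtain
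\begin{align}
P^R&=xy\sum_{w=0}^R x^wA^R_wB^R_w, \label{P}\\
A^R_\ell-A^{R-1}_{\ell-1}&=y\sum_{w=0}^R x^w\,V^R_{\ell,w}\,A^{R-1}_{w-1}, \label{AV}\\
B^R_\ell-B^{R-1}_{\ell-1}&=y\sum_{w=0}^R x^w\,\overline V^R_{w,\ell}\,B^{R-1}_{w-1}. \label{BV}
\end{align}
The next lemma closes this system.

\begin{lem}
We have $V^R_{\ell,w}-\overline V^R_{\ell,w}=A^R_\ell B^R_w$. Moreover, $\overline V^R_{\ell,w}=x^{-1}V^{R-1}_{\ell-1,w-1}$ if $\ell,w\ge1$, and $\overline V^R_{\ell,w}=0$ otherwise.
\end{lem}

\begin{proof}
Let $C$ be the path of the tree from the floor to the ceiling. Changing the root affects only the factors on $C$. If $\ell=0$ or $w=0$, an end edge of $C$ contributes $\beta_-(0)=0$ to $\overline V$. Otherwise, slide along $C$ with $d=1$. By Lemma 3 and \eqref{shift}, this is a bijection from the nonzero terms of $V^{R-1}_{\ell-1,w-1}$ to those of $\overline V^R_{\ell,w}$, and it multiplies weights by $x^{-1}$.

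For the first claim, apply \eqref{tel1} to $C$. Deleting an edge $c$ of $C$ leaves a layout $\Lambda$ counted by $A^R_\ell$ and a layout $\Lambda'$ counted by $B^R_w$, each with a legal tree. The corresponding term is $\sigma_c$ times the product of their weights. Fix $\Lambda$, $\Lambda'$ and their trees. We must show that the sum of $\sigma_c$, over all admissible vertical positions $h\in\mathbb Z$ of $\Lambda'$ and all admissible contacts $c$, is $1$.

Suppose that $\Lambda$ and $\Lambda'$ do not overlap at position $h$. Both are connected, so there is a curve from the far left to the far right that separates them and runs once along each of their mutual contacts $e_1,\dots,e_r$. Put $\varepsilon_i=1$ if $\Lambda$ is below $\Lambda'$ at $e_i$, and $\varepsilon_i=-1$ otherwise. The curve runs eastwards along $e_i$ exactly when $\varepsilon_i=1$.

If the two trees are joined by $e_c$, the sign of the term is $\varepsilon_c$. The pocket of $e_i$ then contains the part of the curve between $e_i$ and $e_c$. So the joined tree is legal if and only if $\varepsilon_i=-1$ for $i<c$ and $\varepsilon_i=1$ for $i>c$. By \eqref{tel2}, position $h$ contributes
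\[
\chi(h+\tfrac12)-\chi(h-\tfrac12),
\]
where $\chi$ is the indicator of the positions without overlap. This expression is also correct when there is an overlap at $h$, since both terms then vanish. Now $\chi=1$ at high positions, and $\chi=0$ at low positions, where the ceiling overlaps the floor. The sum over $h$ is $1$.
\end{proof}

Iterating Lemma 5 gives
\[
V^R_{\ell,w}=\sum_{g=0}^{\min(\ell,w)}x^{-g}A^{R-g}_{\ell-g}B^{R-g}_{w-g},
\]
and $\overline V^R_{\ell,w}$ is the same sum without the term $g=0$. Hence \eqref{AV} and \eqref{BV} become
\begin{align}
A^R_\ell&=A^{R-1}_{\ell-1}+y\sum_{g=0}^{\ell}\sum_{w=g}^{R}x^{w-g}A^{R-1}_{w-1}A^{R-g}_{\ell-g}B^{R-g}_{w-g}, \label{A}\\
B^R_\ell&=B^{R-1}_{\ell-1}+y\sum_{g=1}^{\ell}\sum_{w=g}^{R}x^{w-g}B^{R-1}_{w-1}B^{R-g}_{\ell-g}A^{R-g}_{w-g}. \label{B}
\end{align}
By induction on the degree in $y$ and then on $\ell$, these equations have a unique solution.

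\section{Solution of the functional equations}

\subsection{From two equations to one relation}

A row that contributes $x^{w-g}$ to a weight extends at most $w-g$ beyond the right end of its parent. So $A^R_\ell$ and $B^R_\ell$ have limits $A_\ell,B_\ell\in\mathbb Z[[x,y]]$ as $R\to\infty$. Note that $B_0=1$. Put $s=x/t$ and
\[
\cA(t)=\sum_{\ell\ge0}A_\ell t^\ell,\qquad \cB(s)=\sum_{\ell\ge0}B_\ell s^\ell,\qquad
\Pi=\cA(t)\cB(s)=\sum_{i\in\mathbb Z}\Pi_it^i .
\]
To justify the calculations, write $x=q^2$, $t=q\zeta$ and $s=q/\zeta$. Then every expression below is, up to a power of $q$, a power series in $q$ and $y$ whose coefficients are Laurent polynomials in $\zeta$. We write $\Pi_{\ge0}$ for $\sum_{i\ge0}\Pi_it^i$, and so on.

Equation \eqref{P} says that $P=xy\Pi_0$. Equations \eqref{A} and \eqref{B} say that
\[
(1-t)\cA-1=y\cA\,(1+\Pi_{-1}+t\Pi_{\ge0}),\qquad (1-s)\cB-1=ys\cB\,\Pi_{\le0}.
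\]
Let $X=1/(t\cA)$, $Y=1/(s\cB)$ and $\gamma=1-y-y\Pi_{-1}$. Then $\gamma=1/A_0$, and
\begin{equation}\label{XY}
X=\frac\gamma t-1-y\Pi_{\ge0},\qquad Y=\frac tx-1-y\Pi_{\le0}.
\end{equation}
We add these equations and use $\Pi=1/(xXY)$. The result is
\begin{equation}\label{kernel}
X+Y+\frac{y}{xXY}=\tau-1,\qquad\text{where}\quad \tau=\frac\gamma t+\frac tx-1-\frac Px .
\end{equation}

\subsection{The invariant}

Let $I(u)=(1+u)(\tau-u)+y/(xu)$. By \eqref{kernel},
\[
I(X)-I(Y)=(X-Y)\Big(\tau-1-X-Y-\frac{y}{xXY}\Big)=0 .
\]
On the other hand, \eqref{XY} gives
\begin{align*}
I(X)&=\Big(\frac\gamma t-y\Pi_{\ge0}\Big)\Big(\frac tx+y\Pi_{\ge1}\Big)+\frac{yt\cA}{x},\\
I(Y)&=\Big(\frac tx-y\Pi_{\le0}\Big)\Big(\frac\gamma t+y\Pi_{\le-1}\Big)+\frac{ys\cB}{x}.
\end{align*}
The first expression has no negative powers of $t$, and the second has no positive powers. So both are equal to the constant term of the second, which is $(\gamma+y\Pi_{-1})/x=(1-y)/x$.

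Put
\[
\omega(s)=s\cB(s),\qquad G(\omega)=\frac x\omega+\frac{\omega}{1+\omega}-y\omega .
\]
Solving $I(Y)=(1-y)/x$ for $\tau$, we find
\begin{equation}\label{main}
G(\omega(s))=\gamma s+\frac xs-x-P .
\end{equation}
After multiplication by $s$, this is an identity of power series in $s$, $x$ and $y$.

\subsection{The two critical points}

The derivative of the right side of \eqref{main} in $s$ vanishes at $s_\pm=\pm q/\sqrt\gamma$. Put $\omega_\pm=\omega(s_\pm)$. Since $\omega'(s)$ has constant term $1$, we get
\begin{equation}\label{crit}
G'(\omega_\pm)=0,\qquad G(\omega_\pm)=\pm2q\sqrt\gamma-x-P .
\end{equation}
The first equation contains neither $\gamma$ nor $P$. It can be written as
\begin{equation}\label{lag}
\omega_\pm=\pm q\,\frac{1+\omega_\pm}{\sqrt{1-y(1+\omega_\pm)^2}} .
\end{equation}
The second equation gives $P=-x-\frac12\big(G(\omega_+)+G(\omega_-)\big)$, so $P$ is algebraic. Differentiating in $y$ and using $G'(\omega_\pm)=0$, we obtain
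\begin{equation}\label{dP}
\frac{\partial P}{\partial y}=\frac{\omega_++\omega_-}{2}.
\end{equation}

\section{The enumeration}

We use the transfer theorem \cite[Chapters VI and VII]{FS} in the following form. Suppose that an algebraic power series has a single singularity $z_0$ of least modulus, with leading singular term $c(1-z/z_0)^{-\alpha}$. Then its $N$th coefficient is asymptotic to $cz_0^{-N}N^{\alpha-1}/\Gamma(\alpha)$.

\begin{theo}
The series $P(x,y)$ is algebraic. The number of drained polyominoes with horizontal perimeter $2m$ and vertical perimeter $2n$ is
\begin{equation}\label{formula}
p_{m,n}=\frac{1}{2mn}\binom{m+n-2}{m-1}\binom{2m+2n-2}{2m-1}.
\end{equation}
With $\Delta=\sqrt{1-8z}$, the half-perimeter generating function is
\begin{equation}\label{iso}
P(z,z)=\frac18\sqrt{(3-\Delta)^3(1+\Delta)}-\frac12-z .
\end{equation}
The number of drained polyominoes with perimeter $2N$ is asymptotic to $8^{N-1}N^{-5/2}/\sqrt{3\pi}$.
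\end{theo}

\begin{proof}
Replacing $q$ by $-q$ exchanges $\omega_+$ and $\omega_-$. So \eqref{dP}, \eqref{lag} and Lagrange inversion give
\[
np_{m,n}=[q^{2m}y^{n-1}]\,\omega_+=\frac1{2m}[\omega^{2m-1}y^{n-1}]\,\frac{(1+\omega)^{2m}}{(1-y(1+\omega)^2)^m},
\]
which is \eqref{formula}.

Now set $x=y=z$. By symmetry and \eqref{dP}, the derivative of $P(z,z)$ is $\omega_++\omega_-$. By \eqref{lag}, the quantities $v_\pm=\omega_\pm+1/\omega_\pm$ are the two roots of
\begin{equation}\label{v}
v(v+2)=1/z .
\end{equation}
Let $d_\pm=1/\omega_\pm-\omega_\pm$, so that $d_\pm^2=v_\pm^2-4$. Then $d_+^2+d_-^2=2/z-4$ and $d_+d_-=-\Delta/z$, where the sign is fixed by $\omega_\pm\sim\pm q$. Since $1+\omega_++\omega_-=-(d_++d_-)/2$, we get
\[
1+\frac{d}{dz}P(z,z)=\sqrt{\frac{3-\Delta}{1+\Delta}}=\sqrt3-\frac{2}{\sqrt3}\,\Delta+O(\Delta^2).
\]
Integration gives \eqref{iso}, and the transfer theorem gives the asymptotics.
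\end{proof}

\section{The size exponent}

\subsection{Fish}

Equations \eqref{P}, \eqref{A} and \eqref{B} also count certain objects in which overlaps are ignored. We call them \textit{fish}. A row is now an interval $[a,b]$ of integer columns.

A fish starts from a row $[0,b]$ with a \textit{top piece} $[0,b]$ and a \textit{bottom piece} $[0,b]$. A nonempty top piece $[i,b]$ has two options.
\begin{itemize}
\item It may shrink to $[i+1,b]$.
\item It may receive a new row $[i,b']$, attached by a \textit{seam} $[i,i+g]$, where $g\ge0$ and $i+g\le\min(b,b')$. The piece then becomes $[i+g,b]$. The new row gets the top piece $[i+1,b']$ and the bottom piece $[i+g,b']$.
\end{itemize}
Bottom pieces obey the same rules with top and bottom exchanged, except that $g\ge1$. The construction ends when all pieces are empty. The weight of a fish is $x$, times $yx^{b-a}$ for each row, times $x^{-g}$ for each seam.

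If rows may not pass column $R$, then by \eqref{A} and \eqref{B} a top piece $[i,b]$ generates the weight $A^{R-i}_{b-i}$, and a bottom piece generates $B^{R-i}_{b-i}$. Call $b+1$ the \textit{reach} of the row $[a,b]$. By \eqref{P}, \textit{for given $m$ and $n$, the width of a drained polyomino has the same distribution as the maximal reach in a fish of weight $x^my^n$.}

\begin{lem}
The total weight of fish with a marked row of reach $j$ is $L_j=y(x/\gamma)^jB_{2j-1}$.
\end{lem}

\begin{proof}
Read a fish column by column. Between two consecutive columns, the seams join the rows into \textit{stacks}. A stack of $h$ rows has $h-1$ seams, so it contributes a factor $x$. Distinct stacks develop independently.

In the next column, any of the seams of a stack may end. This divides it into \textit{fresh} stacks, whose top and bottom pieces both begin in that column. The top of a fresh stack receives any number of rows with $g=0$, and then at most one row with $g\ge1$. Its bottom receives at most one row. A row received with $g=0$ starts a stack of its own, which in this column can receive only one row, at the bottom. A stack may stop only if it consists of a single row. The total weight of a sequence of rows with $g=0$, together with their descendants, is $A_0=1/\gamma$.

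Define a \textit{step} on the size $h$ of a stack as follows. First remove a possibly empty sequence of fresh stacks, leaving at least one row, and give each removed stack the total weight of its possible developments. Then add either no row or, with weight $y$, one row. Let $K$ be the matrix of weights of a step.

Consider a bottom piece $[0,\ell]$, and follow the stack whose top row carries this piece. It makes one step in each column, and it begins and ends as a single row. Hence $B_\ell=(K^{\ell+1})_{1,1}$.

Now follow the stacks that lead to the right end of the marked row. We claim that each column contributes $A_0K^2$. There are two cases.

Suppose that we pass into a fresh stack $S$ and stay in it. The first step removes the stacks above $S$ and adds its new top row, if any. The second step removes the stacks below $S$ and adds its new bottom row, if any. The rows with $g=0$ give $A_0$. This accounts for the pairs of steps in which some old row survives.

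Suppose instead that we pass into a row that $S$ receives with $g=0$. The first step removes the stacks above $S$ and adds this row. The earlier rows with $g=0$ give $A_0$. The stack $S$ is still fresh, and the second step removes $S$ and the stacks below it, and possibly adds a bottom row. This accounts for the remaining pairs of steps.

The first row contributes $xy$, there are $j$ columns, and there are $j-1$ gaps between them. So $L_j=xy\cdot x^{j-1}A_0^j(K^{2j})_{1,1}$, as claimed.
\end{proof}

\subsection{The moments of the reach}

Choose uniformly a fish with $m+n=N$ and with one marked row. Let $J_N$ be the reach of that row.

\begin{lem}
For each integer $k\ge1$, we have $\mathbb E\,(2J_N)^{2k}\sim \dfrac{\Gamma(1+3k/2)}{k!}\,N^{3k/2}$ as $N\to\infty$.
\end{lem}

\begin{proof}
Set $x=y=z=q^2$. Lemma 6 gives
\begin{equation}\label{mgf}
\sum_{j\ge1}L_je^{2j\xi}=\frac z2\big(\omega(e^\xi s_+)+\omega(e^\xi s_-)\big).
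\end{equation}
Put $r=q\sqrt\gamma$ and $G_i=G^{(i)}(\omega_+)/i!$. By \eqref{main},
\[
G(\omega(e^\xi s_+))-G(\omega_+)=r\,(2\sinh(\xi/2))^2 .
\]
Since $G_1=0$, Lagrange inversion shows that the part of $\omega(e^\xi s_+)$ that is even in $\xi$ is
\begin{equation}\label{even}
\omega_++\sum_{k\ge1}c_kr^k(2\sinh(\xi/2))^{2k},\qquad
c_k=\frac1{2k}[\eta^{2k-1}]\,(G_2+G_3\eta+\cdots)^{-k}.
\end{equation}
The term with $s_-$ is obtained by replacing $q$ by $-q$.

We locate the singularities. By \eqref{v}, $v_+=-1+\sqrt{1+q^2}/q$. In the unit disc, $v_+^2=4$ only at $q_0=1/\sqrt8$. Hence $\omega_+$ is analytic in the unit disc cut along $[q_0,1)$. For $q\ne0$, it avoids the values $0$, $-1$ and $\pm i$, again by \eqref{v}. Differentiating $G'(\omega_+)=0$ in $q$ gives
\[
G_2\,\frac{d\omega_+}{dq}=q(1+\omega_+^{-2}),
\]
so $G_2\ne0$ there. Also $r=(G(\omega_+)-G(\omega_-))/4$ by \eqref{crit}. Thus each even derivative of \eqref{mgf} at $\xi=0$ is an algebraic series in $z$ whose only singularity in $|z|\le\frac18$ is $z=\frac18$.

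As $q\to q_0$, equation \eqref{v} gives $\omega_+=1-\frac2{\sqrt3}\Delta+O(\Delta^2)$, while $\omega_-$ is analytic and tends to $\sqrt3-2$. It follows that
\[
G_2\sim\frac{\sqrt3}{8}\Delta,\qquad G_3\to-\frac1{16},\qquad r\to\frac{3\sqrt3}{16}.
\]
The most singular term of $c_k$ is $\frac1{2k}\binom{3k-2}{2k-1}(-G_3)^{2k-1}G_2^{1-3k}$. So the derivative of order $2k$ of \eqref{even} at $\xi=0$ is asymptotic to
\[
2\sqrt3\,\frac{(3k-2)!}{(k-1)!}\,8^{-k}\Delta^{1-3k},
\]
and the term with $s_-$ stays bounded. For $k=0$, the leading singular term is $-\frac2{\sqrt3}\Delta$. The transfer theorem now gives
\[
\mathbb E\,(2J_N)^{2k}\sim \frac{6\sqrt\pi\,\Gamma(3k-1)}{8^k\,\Gamma(k)\,\Gamma((3k-1)/2)}\,N^{3k/2}.
\]
The duplication formula reduces this to the stated expression.
\end{proof}

\subsection{The width and the height}

\begin{theo}
Let $W_N$ be the width of a uniformly random drained polyomino with perimeter $2N$. For every $\epsilon>0$ there is a $c>0$ such that, for all large $N$,
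\[
\mathbb P\big(cN^{3/4}\le W_N\le N^{3/4+\epsilon}\big)\ge1-\epsilon .
\]
The same holds for the height and for the diameter.
\end{theo}

\begin{proof}
We may regard $W_N$ as the maximal reach in a uniformly random fish with $m+n=N$. Its number of rows $n$ has mean $N/2$, because $p_{m,n}=p_{n,m}$. So the expected number of its rows with reach in a set $D$ is $\frac N2\mathbb P(J_N\in D)$.

In particular, $\mathbb P(W_N>N^{3/4+\epsilon})\le\frac N2\mathbb P(J_N>N^{3/4+\epsilon})$. This tends to $0$ by Markov's inequality and Lemma 7 with $2k\epsilon>1$.

Next, the numbers $\Gamma(1+3k/2)/k!$ are the moments of $1/S$, where $S$ is the positive stable variable with $\mathbb E\,e^{-uS}=e^{-u^{2/3}}$. Indeed,
\[
\mathbb E\,S^{-k}=\frac1{\Gamma(k)}\int_0^\infty u^{k-1}e^{-u^{2/3}}\,du=\frac{\Gamma(1+3k/2)}{k!}.
\]
Their exponential generating function is entire, so they determine the distribution. Hence $4J_N^2/N^{3/2}$ converges in distribution to $1/S$, which has no atom at $0$. If $W_N\le w$, then all $n$ rows have reach at most $w$. Therefore
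\[
\mathbb P(W_N\le cN^{3/4})\le\mathbb P(n<N/3)+\tfrac32\,\mathbb P(J_N\le cN^{3/4}).
\]
The first term on the right tends to $0$ by \eqref{formula} and Stirling's formula. The limit of the second is as small as we wish when $c$ is small.

By reflection in the main diagonal, the height has the same distribution as the width. The diameter lies between the width and the sum of the width and the height.
\end{proof}

\section{Comparison to self-avoiding polygons}

The table gives the numbers of diagonally convex polyominoes \cite{Feretic}, self-avoiding polygons \cite{book} and drained polyominoes.

\begin{center}
\begin{tabular}{l|rrrrrrr}
perimeter & 4 & 6 & 8 & 10 & 12 & 14 & 16\\ \hline
diagonally convex & 1 & 2 & 7 & 28 & 122 & 556 & 2618\\
self-avoiding & 1 & 2 & 7 & 28 & 124 & 588 & 2938\\
drained & 1 & 2 & 7 & 30 & 146 & 772 & 4331
\end{tabular}
\end{center}

The first differences can be checked by hand. At perimeter $10$, the two extra objects are the slit $2\times2$ squares. For $m=n=3$ there are $72$ self-avoiding polygons, $6$ polyominoes with a horizontal slit and $6$ with a vertical slit, in agreement with $p_{3,3}=84$.

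The growth constant per unit of half-perimeter is $8$ for drained polyominoes, whereas the numerical estimate for self-avoiding polygons is about $6.96$ \cite{book}. So Theorems 1 and 2 do not imply the corresponding statements for self-avoiding polygons. Those would follow if one could show that the exponents are unchanged when the permitted self-touches are forbidden. We have also left the area aside, because twisting and stretching do not preserve it. Theorem 2 shows that the typical area of a drained polyomino is at most $N^{3/2+o(1)}$, and it would be interesting to find its limit law.

\begin{thebibliography}{99}

\bibitem{BBMR} O. Bernardi, M. Bousquet-M\'{e}lou and K. Raschel, Counting quadrant walks via Tutte's invariant method, arXiv:1708.08215.

\bibitem{BI} D. C. Brydges and J. Z. Imbrie, Branched polymers and dimensional reduction, \textit{Ann. of Math.} 158 (2003), 1019--1039.

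\bibitem{Delest} M.-P. Delest, Generating functions for column-convex polyominoes, \textit{J. Combin. Theory Ser. A} 48 (1988), 12--31.

\bibitem{fish} E. Duchi, V. Guerrini, S. Rinaldi and G. Schaeffer, Fighting fish: enumerative properties, arXiv:1611.04625.

\bibitem{DCS} H. Duminil-Copin and S. Smirnov, The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$, \textit{Ann. of Math.} 175 (2012), 1653--1665.

\bibitem{Feretic} S. Fereti\'{c}, The perimeter generating function for nondirected diagonally convex polyominoes, arXiv:1907.09409.

\bibitem{FS} P. Flajolet and R. Sedgewick, \textit{Analytic Combinatorics}, Cambridge University Press, 2009.

\bibitem{book} A. J. Guttmann (ed.), \textit{Polygons, Polyominoes and Polycubes}, Lecture Notes in Physics 775, Springer, 2009.

\bibitem{KW} R. Kenyon and P. Winkler, Branched polymers, \textit{Amer. Math. Monthly} 116 (2009), 612--628.

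\bibitem{Nienhuis} B. Nienhuis, Exact critical point and critical exponents of $O(n)$ models in two dimensions, \textit{Phys. Rev. Lett.} 49 (1982), 1062--1065.

\bibitem{OpenAIwalks} OpenAI, Mass and covering exponents for fixed-length honeycomb walks, preprint, 2026, github.com/openai/math.

\bibitem{OpenAIpolygons} OpenAI, Radial transfer estimates and polygon length laws for honeycomb walks, preprint, 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
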